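\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\eg}{\mathrm{eg}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Forb}{\mathrm{Forb}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{conj}[defn]{Conjecture}

\title{\bf The number of excluded minors for a non-orientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the number of excluded minors for the non-orientable surface of genus $g$ up to an exponential factor: it lies between $(cg)^g$ and $(Cg)^g$. The lower bound holds for every surface of Euler genus $g$, even if one only counts excluded minors whose treewidth is linear in $g$. It comes from a counting argument on random cubic graphs, and from an inequality between the degrees of a graph and its number of edge-disjoint cycles.
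\end{abstract}

\section{Introduction and main results}

\paragraph{Kuratowski theorems for surfaces.}
A graph is an \emph{excluded minor} for a closed surface $\Sigma$ if it does not embed in $\Sigma$ but all its proper minors do. We write $\Forb(\Sigma)$ for the set of these graphs, up to isomorphism. For the sphere, this set consists of $K_5$ and $K_{3,3}$. It is always finite, as proved by Archdeacon and Huneke~\cite{AH89} for non-orientable surfaces and by Robertson and Seymour~\cite{RS90} in general. The only other surface for which it is known is the projective plane, which has $35$ excluded minors~\cite{GHW79,Arc81}. For the torus, more than $17\,000$ have been found~\cite{MW18}.

\paragraph{Growth with the genus.}
Since complete lists seem out of reach, one would like to know at least how long they are. Upper bounds come from bounds on the size of an excluded minor. Seymour~\cite{Sey93} gave one which is doubly exponential in the Euler genus $g$. Houdaigoui and Kawarabayashi recently made it quasi-polynomial~\cite{HK1} and then polynomial~\cite{HK2}, which gives $|\Forb(\Sigma)|\le\exp(g^{O(1)})$. In the other direction, gluing Kuratowski graphs along cut vertices produces exponentially many excluded minors. We are not aware of an earlier superexponential lower bound for non-orientable surfaces.

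\paragraph{Counting excluded minors.}
Our main result gives the order of growth for the non-orientable surface $N_g$, the connected sum of $g$ projective planes.

\begin{thm}[Enumeration]\label{thm_count}
There are absolute constants $c,C>0$ such that for every $g\ge1$,
\[(cg)^g\le|\Forb(N_g)|\le(Cg)^g.\]
In other words, $\log|\Forb(N_g)|=g\log g+O(g)$.
\end{thm}

The lower bound does not depend on orientability, and the graphs that it produces have no small balanced separators.

\begin{thm}[Excluded minors of linear treewidth]\label{thm_lower}
There is a constant $c>0$ such that every closed surface of large enough Euler genus $g$ has at least $(cg)^g$ excluded minors of treewidth at least $cg$.
\end{thm}

\paragraph{Degrees and disjoint cycles.}
The proof of Theorem~\ref{thm_lower} does not exhibit any excluded minor. Like the argument of Guth, Parlier and Young on pants decompositions~\cite{GPY11}, it compares two counts that are only known up to exponential factors. There are about $g^g$ cubic graphs with slightly more than $2g$ vertices, and most of them barely fail to embed. Each of these contains an excluded minor, so it is enough to show that one excluded minor lies in only exponentially many of them.

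The difficulty comes from vertices of large degree, since a vertex of degree $d$ can be expanded into a cubic tree in roughly $d^d$ ways. The next inequality shows that large degrees force many edge-disjoint cycles. These cycles can all be used as faces, and the graph would then embed.

\begin{thm}[Degrees and edge-disjoint cycles]\label{thm_degrees}
Let $H$ be a simple graph with $m\ge1$ edges and no cut edge, and let $\nu(H)$ be the largest number of edge-disjoint cycles in $H$. Then
\[\sum_{v}\deg(v)\log\deg(v)\le24\,\nu(H)\log m+5m.\]
\end{thm}

The proof combines the greedy packing of Erd\H{o}s and P\'osa~\cite{EP62} with non-backtracking walks, used as in~\cite{AHL02}.

\paragraph{The matching upper bound.}
For the upper bound in Theorem~\ref{thm_count}, a polynomial bound on the size of excluded minors is not enough. We need to know that they have $O(g)$ edges, and we include a proof. It studies nested cycles, as do~\cite{Sey93,Tho97}. In particular, Lemma~\ref{lem_nested} is a local form of the logarithmic bound of~\cite{HK1}, in which the genus is replaced by the perimeter of a disc. The passage from an isoperimetric inequality for discs to a bound linear in the genus follows the strategy of Postle and Thomas~\cite{PT18}.

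\paragraph{Organization of the paper.}
Section~\ref{sec_prel} collects the facts on surfaces that we use, and two enumerative estimates. Theorems~\ref{thm_degrees} and~\ref{thm_lower} are proved in Section~\ref{sec_lower}. Section~\ref{sec_patches} deals with the planar parts of an excluded minor, and Section~\ref{sec_upper} completes the proof of Theorem~\ref{thm_count}. Two conjectures are stated in Section~\ref{sec_conj}.

\section{Preliminaries}\label{sec_prel}

\subsection{Definitions}

We refer to~\cite{MT01} for standard facts on graphs and surfaces. The \emph{Euler genus} of a closed connected surface is $2-\chi$. The Euler genus $\eg(G)$ of a graph is the least Euler genus of a surface in which it embeds. It is additive over components and blocks~\cite{SB77}, and adding an edge or identifying two vertices increases it by at most $2$. We write $\tw(G)$ for the treewidth of $G$, and $r(G)$ for the dimension of its cycle space. Neither increases when we take a minor. An excluded minor is simple and has no isolated vertex.

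Let $F$ be a compact surface, possibly disconnected and with boundary. We cap its boundary circles with discs, and let $\gamma(F)$ be the sum of the Euler genera of the resulting components. If a graph $X$ is drawn in a surface, then $\gamma(X)$ denotes the value of $\gamma$ on a regular neighbourhood of $X$. We will use three standard facts.
\begin{itemize}
\item[(F1)] If $F_1,\dots,F_k$ are disjoint subsurfaces of $F$, then $\sum_i\gamma(F_i)\le\gamma(F)$.
\item[(F2)] Gluing a disc to $F$ along $s$ disjoint boundary arcs increases $\gamma$ by at most $2s$.
\item[(F3)] $F$ embeds in $N_g$ if and only if $\gamma(F)<g$, or $\gamma(F)=g$ and $F$ is not orientable.
\end{itemize}
In particular, every $G\in\Forb(N_g)$ satisfies $g\le\eg(G)\le g+2$.

A connected graph of Euler genus $h$ has a cellular embedding in a surface of Euler genus $h$. For any graph cellularly embedded in such a surface, one can add $h$ edges to any spanning tree so that the complement of the resulting subgraph is an open disc. This is the \emph{tree--cotree decomposition}~\cite{Epp03}.

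\subsection{Two results on genus and minors}

The following theorems are only needed for the upper bound. The first one is due to Archdeacon. It is stated in~\cite{Arc86} for the non-orientable genus, which differs from $\eg$ by at most $1$.

\begin{lem}[\cite{Arc86}]\label{lem_additive}
For every $b$, there is $a(b)$ such that if two edge-disjoint graphs $H$ and $J$ share at most $b$ vertices, then
\[|\eg(H\cup J)-\eg(H)-\eg(J)|\le a(b).\]
\end{lem}

A \emph{rooted graph} has a list of distinct labelled vertices, called roots. A \emph{rooted minor} is obtained by deleting edges, deleting non-root vertices, and contracting edges with at least one non-root end. The second result is the labelled form of the graph minor theorem.

\begin{lem}[\cite{RS04,RS10}]\label{lem_wqo}
Every infinite sequence of rooted graphs with the same root labels has an infinite subsequence in which each term is a rooted minor of the next.
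\end{lem}

\subsection{Enumerative estimates}

\begin{lem}\label{lem_count_graphs}
For $1\le h\le m$, there are at most $e^{O(m)}h^h$ graphs with no isolated vertex, at most $m$ edges and Euler genus at most $h$.
\end{lem}

\begin{proof}
Joining the components by fewer than $m$ marked edges does not change the Euler genus, so it is enough to count connected graphs. Take a cellular embedding of Euler genus $h'\le h$ and a tree--cotree decomposition. The graph is determined by three pieces of data:
\begin{itemize}
\item a plane tree carrying $2h'$ additional half-edges;
\item a pairing of these half-edges, each pair being twisted or not;
\item a family of non-crossing chords in the complementary disc.
\end{itemize}
There are $e^{O(m)}$ choices for the first and the third, and at most $(4h)^h$ for the second.
\end{proof}

\begin{lem}\label{lem_cubic}
There is $\alpha>0$ such that for every large even $n$, at least $(\alpha n)^{n/2}$ pairwise non-isomorphic connected cubic graphs $G$ on $n$ vertices satisfy
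\[\tw(G)\ge\alpha n\qquad\text{and}\qquad\eg(G)\ge\frac n2-\frac{5n}{\log n}.\]
\end{lem}

\begin{proof}
There are $n^{3n/2}e^{O(n)}$ labelled cubic graphs on $n$ vertices~\cite{Bol01}. Let $G$ be a uniform one. After dividing by $n!$, it is enough to show that $G$ has the required properties with probability tending to $1$. By~\cite{Bol88}, it is an expander with such probability, so it is connected and has linear treewidth.

Call a cycle \emph{short} if its length is at most $\frac12\log_2n$. In this range, the configuration model shows that the expected number of cycles of length $j$ is $O(2^j)$. We may therefore assume that $G$ has at most $n^{2/3}$ short cycles. Consider a cellular embedding of $G$ with $p\ge2$ faces. The edges that occur exactly once on the boundary of a given face contain a cycle, and each cycle arises in this way from at most two faces. The face lengths sum to $3n$, so
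\[p\le2n^{2/3}+\frac{6n}{\log_2n}\le\frac{5n}{\log n}.\]
This also holds if $p=1$. The embedding has Euler genus $n/2+2-p$, which gives the result.
\end{proof}

\section{The lower bound}\label{sec_lower}

\subsection{Edge-disjoint cycles}

We first explain how disjoint cycles lower the genus.

\begin{lem}\label{lem_faces}
If a graph $H$ does not embed in a given closed surface of Euler genus $g$, then $r(H)-\nu(H)\ge g$.
\end{lem}

\begin{proof}
Take $\nu(H)$ edge-disjoint cycles and orient them. At each vertex, choose a cyclic order in which the outgoing edge of each of these cycles comes just after its incoming edge. In the resulting orientable embedding, each of the cycles bounds a face. These faces cover at most one side of each edge, so every component has at least one more face. By Euler's formula, $H$ embeds in an orientable surface of Euler genus at most $r(H)-\nu(H)$. If this number were less than $g$, then $H$ would embed in every surface of Euler genus $g$.
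\end{proof}

To prove Theorem~\ref{thm_degrees}, we remove cycles one at a time. We do so in a subgraph with even degrees, so that no vertex of degree one ever appears.

\begin{proof}[Proof of Theorem~\ref{thm_degrees}]
Let $E$ be a subgraph of $H$ with at least one edge, in which all the degrees $d_v$ are even. We ignore its isolated vertices, so it has at most $m$ vertices. We claim that $E$ contains a cycle $C$ with
\begin{equation}\label{eq_light}
\prod_{v\in C}(d_v-1)\le m^6.
\end{equation}
Run a non-backtracking random walk in $E$ from a fixed oriented edge. The probability of a given walk is $1/w$, where $w$ is the product of $d_v-1$ over its inner vertices. Stop as soon as the walk revisits a vertex or $w>m$. At that time, we have $w\le m^2$. If some stopped walk revisits a vertex, it contains a cycle satisfying~\eqref{eq_light}. Otherwise, all the stopped walks are paths of probability less than $1/m$. There are then more than $m$ of them, and two end at the same vertex. Their union contains a cycle. The inner vertices of the two paths contribute at most $m^4$ to its product and the two common ends at most $m^2$, which proves the claim.

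Removing the edges of $C$ keeps the degrees even, and divides $\prod_v(d_v-1)!!$ by the left-hand side of~\eqref{eq_light}, where $(-1)!!=1$. No edge is left after at most $\nu(H)$ such steps. Since $(2k-1)!!\ge k!\ge(k/e)^k$, we obtain
\begin{equation}\label{eq_even}
\sum_v\frac{d_v}{2}\log\frac{d_v}{2e}\le6\,\nu(H)\log m.
\end{equation}
This also holds if $E$ has no edge.

Now let $E$ be a uniform element of the cycle space of $H$ over $\mathbb F_2$. Every edge of $H$ lies on a cycle, so it belongs to $E$ with probability $1/2$. Thus $d_v$ has mean $\deg(v)/2$. By~\eqref{eq_even} and Jensen's inequality,
\[\sum_v\frac{\deg(v)}4\log\frac{\deg(v)}{4e}\le6\,\nu(H)\log m.\]
The theorem follows, because the degrees sum to $2m$ and $2\log(4e)<5$.
\end{proof}

\subsection{Cubic graphs with a given minor}

\begin{proof}[Proof of Theorem~\ref{thm_lower}]
Let $\Sigma$ have large Euler genus $g$, and let $n$ be the least positive even integer with $n/2-5n/\log n>g$. Then $n=2g+O(g/\log g)$. Let $\mathcal G$ be the family of Lemma~\ref{lem_cubic}. No member of $\mathcal G$ embeds in $\Sigma$, so each one has a minor in $\Forb(\Sigma)$. We set
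\[\delta=\frac n2+1-g=O\left(\frac n{\log n}\right).\]

Fix $H\in\Forb(\Sigma)$ which is a minor of some $G\in\mathcal G$. We have $r(H)\le r(G)=g+\delta$, so Lemma~\ref{lem_faces} gives
\begin{equation}\label{eq_delta}
\nu(H)\le\delta\qquad\text{and}\qquad r(G)-r(H)\le\delta.
\end{equation}
Let $H^\circ$ be obtained from $H$ by deleting its cut edges, and then its isolated vertices. It has the same cycles as $H$, at most $3n/2$ edges, and at most $\delta$ components. Denote its degrees by $d_v$. By Theorem~\ref{thm_degrees} and~\eqref{eq_delta},
\begin{equation}\label{eq_entropy}
\sum_vd_v\log d_v=O(n).
\end{equation}

We now rebuild $G$ from $H^\circ$ in three steps.
\begin{enumerate}
\item The graph $G$ contains a subgraph $G'$ obtained from $H^\circ$ by replacing each vertex of degree $d\ge4$ by a cubic tree with $d$ labelled leaves, and then subdividing edges. There are $(2d-5)!!\le(2d)^d$ such trees, and $e^{O(n)}$ choices for the subdivision. By~\eqref{eq_entropy}, this leaves $e^{O(n)}$ possibilities for $G'$.
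\item Since $G$ is connected, we can reach all its other vertices by attaching disjoint trees to $G'$. The degrees are at most $3$, so there are $e^{O(n)}$ choices.
\item If $G'$ has $k$ components, then $r(G)-r(G')+k-1\le2\delta$ edges remain. They can be added in at most $n^{4\delta}=e^{O(n)}$ ways.
\end{enumerate}
Hence $H$ is a minor of at most $e^{O(n)}$ members of $\mathcal G$, uniformly in $H$. The number of such graphs $H$ is therefore at least $(\alpha n)^{n/2}e^{-O(n)}\ge(cg)^g$.

It remains to show that each of them has linear treewidth. Fix $D\ge4$, and let $Z$ be the set of vertices of degree $3$ in $G'$ that come from vertices of $H^\circ$ of degree larger than $D$. By~\eqref{eq_entropy}, we have $|Z|=O(n/\log D)$. Delete from $G$ the set $Z$ and the edges of the third step. What remains has treewidth at most $D(\tw(H)+1)$. Indeed, in a tree decomposition of $H^\circ$, we can drop the vertices of degree larger than $D$ and replace each other vertex by the at most $D$ vertices of its tree. Subdividing edges and adding pendant or isolated trees preserves the bound. It follows that
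\[\alpha n\le\tw(G)\le2\delta+O\left(\frac n{\log D}\right)+D(\tw(H)+1).\]
Taking for $D$ a large constant gives $\tw(H)\ge cg$, after decreasing $c$ if necessary.
\end{proof}

\section{Planar parts of excluded minors}\label{sec_patches}

In this section, $G$ is an excluded minor for $N_g$. All the constants are independent of $G$ and $g$.

\begin{defn}
A \emph{patch} of $G$ is a plane graph $P$ with a set $\partial P$ of \emph{boundary vertices}, such that $G$ is obtained from the disjoint union of $P$ and some graph $H$ by identifying each vertex of $\partial P$ with a vertex of $H$. Several boundary vertices may be identified with the same vertex. We call $P$ a \emph{disc patch} if all the vertices of $\partial P$ are incident to its outer face. We write $|P|$ for the number of edges of $P$.
\end{defn}

\subsection{Patches with a bounded boundary}

\begin{lem}\label{lem_bounded}
For every $b$, there is an integer $f(b)$ such that every patch with $|\partial P|\le b$ satisfies $|P|\le f(b)$.
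\end{lem}

\begin{proof}
The point is that, in an embedding of the rest of the graph, the room left for $P$ has only finitely many possible shapes.

Call \emph{bridge} a component of $P-\partial P$ together with the edges joining it to $\partial P$. The ends of these edges in $\partial P$ are its \emph{attachments}. Since $P$ has no $K_{3,3}$ minor, at most two bridges have the same set of three or more attachments. Suppose that two bridges have the same set of at most two attachments. Then the first can be drawn in a disc with its attachments on the boundary. Contract it to an edge if its attachments give two distinct vertices of $G$, and delete it otherwise. This proper minor embeds in $N_g$. The bridge can then be drawn back along that edge, or in a corner or a face, a contradiction. Hence there are at most $2^{b+1}$ bridges. At most $b^2$ edges lie in no bridge, so it is enough to bound the size of a bridge.

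The image of a bridge is a subgraph $J$ of $G$, which we root at the images of its attachments. It satisfies $\eg(J)\le2b$. Assume that the sizes are unbounded. By Lemma~\ref{lem_wqo}, there are graphs $G_i=H_i\cup J_i\in\Forb(N_{g_i})$, where $J_i$ is such a subgraph and meets $H_i$ exactly in its roots, and $J_{i-1}$ is a rooted minor of $J_i$ with fewer edges. For $i\ge2$, the graph $H_i\cup J_{i-1}$ is a proper minor of $G_i$, so we can embed it in $N_{g_i}$.

Remove an open regular neighbourhood of $H_i$, and let $R_i$ be the component of what remains that contains the non-root vertices of $J_{i-1}$. Mark each point where an edge of $J_{i-1}$ crosses $\partial R_i$, and label it by the root to which this edge leads. Say that a rooted graph $Y$ \emph{fits} in $R_i$ if it can be drawn there with each edge at a root $v$ ending at some mark labelled $v$. Several edges may use the same mark. This property passes to rooted minors, and it implies that $H_i\cup Y$ embeds in $N_{g_i}$. Since $\eg(G_i)\ge g_i$, Lemma~\ref{lem_additive} gives
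\[g_i-\eg(H_i)\le2b+a(b),\qquad\text{and}\qquad\eg(Y)\le2b+2a(b)\ \text{ if $Y$ fits in $R_i$.}\]

We simplify $R_i$ by capping its unmarked boundary circles, and by merging consecutive marks that have the same label. This does not change which graphs fit. The following quantities are now bounded in terms of $b$.
\begin{itemize}
\item The number $\gamma(R_i)$, which is at most $g_i-\eg(H_i)$ by (F1).
\item The number of boundary circles. If $2k$ circles carry the label $v$, we can enclose them two by two in $k$ disjoint pairs of pants. In each of these fits a copy of $K_5$ rooted at $v$, with three edges going to one circle and one edge to the other. The union of these copies has Euler genus $k$.
\item The number of marks on a circle. If there are $k$ places where a label $u$ is followed by a label $v\ne u$, we can put a vertex next to each place, join it to the two marks, and join all these vertices to one more vertex. This is a copy of $K_{3,k}$, whose Euler genus is at least $(k-2)/2$.
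\end{itemize}
So there are $i<j$ such that the marked surfaces $R_i$ and $R_j$ are homeomorphic. The graph $J_{j-1}$ fits in $R_j$, so its rooted minor $J_i$ fits in $R_i$. Then $G_i$ embeds in $N_{g_i}$, a contradiction.
\end{proof}

\subsection{Nested cycles}

\begin{lem}\label{lem_nested}
A disc patch $P$ with $b\ge2$ boundary vertices contains $O(\log b)$ pairwise disjoint nested cycles. Consequently, $\tw(P)=O(\log b)$.
\end{lem}

\begin{proof}
A plane graph with at most $t$ disjoint nested cycles is $(t+1)$-outerplanar, so it has treewidth $O(t)$~\cite{Bod98}. It is therefore enough to prove the first claim. We will delete a central edge, embed the rest of $G$, and show that the genus used by successive annuli grows geometrically.

Take a family of disjoint nested cycles of $P$, and let $e$ be an edge of the innermost one. Discard the outermost cycle, so that the others avoid $\partial P$. Discard also the $f(5)+1$ innermost cycles. Group the remaining ones into consecutive triples $(C_i,C_i',C_i'')$, listed from the inside out. Let $A_i$ be the part of $P$ in the closed annulus between $C_i$ and $C_i''$. We fix an embedding of $G-e$ in $N_g$ and write $\gamma_i=\gamma(A_i)$. We claim that for each $i$, there is an integer $s$ such that
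\begin{equation}\label{eq_growth}
1\le s\le\min(b,11\gamma_i)\qquad\text{and}\qquad\gamma_1+\dots+\gamma_{i-1}\le2s.
\end{equation}
The partial sums $\Gamma_i=\gamma_1+\dots+\gamma_i$ then satisfy $\Gamma_1\ge1$, $\Gamma_i\ge\frac{23}{22}\Gamma_{i-1}$ and $\Gamma_{i-1}\le2b$, which proves the lemma. We now fix $i$ and write $C=C_i$.

\emph{Step 1: a minimum cut.}
By Menger's theorem, there are disjoint paths $L_1,\dots,L_k$ in $P$ from $C$ to $\partial P$, and vertices $x_j\in L_j$, such that $S=\{x_1,\dots,x_k\}$ separates $C$ from $\partial P$. Each $L_j$ meets $C$ only at its first vertex $u_j$, and $\partial P$ only at its last. We number the paths in the cyclic order of the $u_j$ along $C$, with indices modulo $k$.

Let $Q$ be obtained from $P$ by deleting the components of $P-S$ that meet $\partial P$. It is a patch with boundary $S$, and it contains $C$ and everything inside $C$. Thus $|Q|>f(5)$, so $6\le k\le b$. Let $Q^+$ be a copy of $Q$ with a pendant edge added at each $x_j$. The parts of the $L_j$ after $x_j$ avoid $Q$ and reach the outer face. Hence $Q^+$ can be drawn in a disc $\Delta$, with the free ends of the pendant edges on $\partial\Delta$ in the order $1,\dots,k$.

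Let $X$ be the subgraph of $G-e$ formed by the edges outside $Q$, the cycle $C$, and the parts of the $L_j$ from $u_j$ to $x_j$. If we attach the $j$-th free end of $Q^+$ to the vertex $u_j$ of $X$ for every $j$, we obtain a graph which has $G$ as a minor. Call \emph{spokes} the edges of $X$ that meet $C$ but do not belong to it. Spokes only meet $C$ at the vertices $u_j$, and each $u_j$ has at least one.

Say that $j$ is \emph{good} if, in $N_g$, all the spokes at $u_j$ and $u_{j+1}$ lie on the same side of the arc of $C$ from $u_{j-1}$ to $u_{j+2}$. We let $s\le b$ be the number of indices that are not good.

\emph{Step 2: the bound $s\le11\gamma_i$.}
Let $L_j'$ be the path $L_j$ stopped at its first visit to $C_i''$. In the plane, these paths cut the annulus into $k$ sectors. The sector between $L_j'$ and $L_{j+1}'$ is crossed by a subpath $M_j$ of $C_i'$. Let $W_j$ be the part of $A_i$ in the five closed sectors between $L_{j-2}'$ and $L_{j+3}'$, and let $D_j$ be the cycle that bounds it. The interiors of $L_{j-1}',\dots,L_{j+2}'$ and the paths $M_{j-1},M_j,M_{j+1}$ form a connected subgraph $Y_j$ of $W_j-V(D_j)$.

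Every spoke at $u_j$ or $u_{j+1}$ starts a path to $\partial P$ which does not return to $C$. In the plane, this path has to meet $Y_j$ before it meets $D_j$ again. So all these spokes lead to the same component of $W_j-V(D_j)$. If $\gamma(W_j)=0$, then $D_j$ separates the neighbourhood of $W_j$ in $N_g$, and $j$ is good.

The graphs $W_j$ and $W_{j'}$ are disjoint when $j$ and $j'$ are at cyclic distance at least $6$. Thus $A_i$ contains at least $s/11$ disjoint subgraphs with $\gamma\ge1$, and (F1) gives $s\le11\gamma_i$.

\emph{Step 3: gluing $Q$ back.}
Let $F$ be a regular neighbourhood of $X$ in $N_g$. The graphs $A_1,\dots,A_{i-1}$ and $X$ are disjoint, so (F1) gives $\gamma(F)\le g-\Gamma_{i-1}$.

If $s=0$, then $C$ is two-sided and has no spoke on one side. This side gives a boundary circle of $F$, which we cap with $\Delta$. The graph $G$ embeds in the new surface. This surface has the same $\gamma$ and the same orientability as $F$, so it embeds in $N_g$ by (F3). This is impossible, so $s\ge1$.

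The indices that are not good cut the cyclic sequence $u_1,\dots,u_k$ into $s$ intervals. For each interval, an arc of $\partial F$ passes next to its vertices in order: we follow the side of $C$ that has no spoke, or take any corner if the interval is a single vertex. These arcs are disjoint. We glue $\Delta$ to $F$ along them, matching each free end of $Q^+$ with the corresponding $u_j$. By (F2), the graph $G$ embeds in a surface with $\gamma\le g-\Gamma_{i-1}+2s$. By (F3), this number is at least $g$, which completes the proof of~\eqref{eq_growth}.
\end{proof}

\subsection{An isoperimetric inequality}

\begin{prop}\label{prop_iso}
There is an integer $\kappa\ge1$ such that every disc patch with $|\partial P|\ge2$ satisfies $|P|\le\kappa|\partial P|$.
\end{prop}

\begin{proof}
We prove $|P|\le\kappa(b-\sqrt b)$ by induction on $b=|\partial P|\ge2$. By Lemma~\ref{lem_bounded}, we can choose $\kappa$ so that this holds up to any fixed value of $b$. We may therefore assume that $b$ is large.

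Draw $P$ in a disc with $\partial P$ on the boundary. Divide the boundary into four arcs, each containing at least $\lfloor b/4\rfloor$ vertices, and let $t=\tw(P)+2=O(\log b)$. Suppose that both pairs of opposite arcs are joined by $t$ disjoint paths. The unions of one path from each family then form a bramble of order at least $t$, which forces $\tw(P)\ge t-1$, a contradiction. By the planar form of Menger's theorem, some curve joins two opposite arcs and meets $P$ only in vertices, fewer than $t$ of them.

This curve cuts $P$ into two disc patches. Their numbers $b_1,b_2$ of boundary vertices lie in $[b/5,4b/5]$, and $b\le b_1+b_2\le b+2t$. In particular, $\sqrt{b_1}+\sqrt{b_2}\ge\frac43\sqrt b$. By induction,
\[|P|\le\kappa\left(b+2t-\tfrac43\sqrt b\right)\le\kappa(b-\sqrt b).\qedhere\]
\end{proof}

\section{The upper bound}\label{sec_upper}

We now cut the whole surface open into a disc. If the cut is short, then Proposition~\ref{prop_iso} bounds the size of the graph. If it is long, we find many small separators, and Lemma~\ref{lem_bounded} applies between them.

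\begin{prop}\label{prop_size}
Every $G\in\Forb(N_g)$ has $O(g)$ edges.
\end{prop}

\begin{proof}
The components of $G$ are not planar, and their Euler genera sum to at most $g+2$. So it is enough to show that a component $G_0$ with $m$ edges and Euler genus $h\ge1$ satisfies $m=O(h)$. Note that $G_0$ has at most $m$ vertices. We set $\rho=\lfloor m/(22\kappa h)\rfloor$, and may assume $\rho\ge1$.

Embed $G_0$ cellularly in a surface of Euler genus $h$. Let $R$ be the radial graph: its vertices are the vertices and faces of $G_0$, and it has one edge for each corner. For two vertices $u,v$ of $G_0$, let $d(u,v)$ be half their distance in $R$. Adjacent vertices satisfy $d(u,v)=1$. Let $B$ be a maximal set of vertices of $G_0$ at pairwise distance larger than $2\rho$. The balls of radius $\rho$ around its points are disjoint, so
\[|B|\le1+m/\rho=O(h).\]

Let $\Lambda$ be the length of a minimum spanning tree of the metric space $(B,d)$. There is a tree $T\subset R$ that contains $B$ and has at most $2\Lambda$ edges. Every vertex of $R$ is within $4\rho+1$ steps of $T$. Extend $T$ to a spanning tree of $R$ by breadth-first search, add the $h$ edges given by the tree--cotree decomposition, and prune the leaves repeatedly. We obtain a subgraph with at most $2\Lambda+h(8\rho+3)$ edges whose complement is a disc. Cutting along it turns $G_0$ into a disc patch, with one boundary vertex for each of these edges. By Proposition~\ref{prop_iso}, we have $m\le2\kappa\Lambda+11\kappa h\rho$, and hence
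\begin{equation}\label{eq_tree}
\Lambda\ge\frac m{4\kappa}.
\end{equation}

For $j\ge0$, join two points of $B$ if their distance is at most $2j$. We call the connected components \emph{$j$-clusters}, and denote their number by $k_j$. Kruskal's algorithm gives $\Lambda\le2\sum_{j\ge0}(k_j-1)$. If $k_j\ge2$ and $A$ is a $j$-cluster, we define the \emph{layer}
\[M(A,j)=\{v\in V(G_0):d(v,A)=j\}.\]
It is not empty, and its vertices are at distance larger than $j$ from $B\setminus A$. The layers are therefore pairwise disjoint. By~\eqref{eq_tree}, there are at least $m/(8\kappa)$ of them. Call a layer \emph{thin} if it has at most $16\kappa$ vertices. Then at least $m/(16\kappa)$ layers are thin.

Any two clusters are nested or disjoint, so at most $2|B|$ different sets $A$ occur. Each occurs for an interval of values of $j$. Let $q=2f(32\kappa)+3$. For each $A$, list its thin layers by increasing $j$ and divide them into groups of $q$ consecutive ones, leaving out fewer than $q$. To a group with extreme indices $j<j'$, associate the subgraph induced by $M(A,j)\cup M(A,j+1)\cup\dots\cup M(A,j')$.

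This subgraph is attached to the rest of $G$ only through its first and last layers, which contain at most $32\kappa$ vertices. It has at least $q-2$ other vertices, none of them isolated, so it has more than $f(32\kappa)$ edges. By Lemma~\ref{lem_bounded}, it is not planar. These subgraphs are disjoint, so there are at most $h$ groups by (F1). We conclude that
\[\frac m{16\kappa}\le q\,(h+2|B|)=O(h).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_count}]
For large $g$, the lower bound is contained in Theorem~\ref{thm_lower}. It extends to all $g\ge1$ after decreasing $c$, since $\Forb(N_g)$ is not empty. The members of $\Forb(N_g)$ have Euler genus at most $g+2$, and $O(g)$ edges by Proposition~\ref{prop_size}. By Lemma~\ref{lem_count_graphs}, there are at most $e^{O(g)}(g+2)^{g+2}\le(Cg)^g$ of them.
\end{proof}

\section{Conjectures on finer asymptotics}\label{sec_conj}

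The constant $c$ of Theorem~\ref{thm_count} can be computed from the proof. This is not the case for $C$, because of the use of Lemma~\ref{lem_wqo}. We expect that the exponential factor has a well-defined rate.

\begin{conj}
The sequence $\frac1g|\Forb(N_g)|^{1/g}$ converges as $g\to\infty$.
\end{conj}

The upper bound does not extend to orientable surfaces by the same argument, since the gluing in the proof of Lemma~\ref{lem_nested} may create crosscaps. This obstacle is a real one. A graph embedded in the projective plane with face-width $k\ge3$ has orientable genus $\lfloor k/2\rfloor$~\cite{FHRR95}, and the minor-minimal embeddings of face-width $k$ have of order $k^2$ edges~\cite{Ran97}. We expect that these graphs determine the order of growth in the orientable case.

\begin{conj}
If $S_h$ is the orientable surface with $h$ handles, then $\log|\Forb(S_h)|$ is of order $h^2$.
\end{conj}

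\end{document}
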